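\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbf P}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fn}{\mathfrak n}
\newcommand{\ph}{\varphi}
\DeclareMathOperator{\osc}{osc}
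\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\cov}{cov}

\title{The maximum of the sine-Gordon field\\ at the Kosterlitz--Thouless transition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to tight fluctuations, the maximum of the massless lattice sine-Gordon field on the two-dimensional torus of side $N$, at small activity and in the region where the cosine is marginal. The usual coefficient $3/4$ of the $\log\log N$ correction does not survive there. It becomes $1/4$ on the Kosterlitz--Thouless line, and $5/4$ in the interacting continuum scaling at $\beta=8\pi$. Both values follow from one formula, in which the centring is shifted by a multiple of the logarithm of the ratio of the bare to the renormalised coupling. The proof uses a renormalisation group to write the law of the scale increments at a point as a product of random operators, and establishes ballot estimates for this product.
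\end{abstract}

\section{Introduction and main results}

Let $\Lambda=(\Z/N\Z)^2$. For $\ph\in\R^\Lambda$ let $\bar\ph$ be its spatial average and let $Q(\ph)=\frac12(\ph,-\Delta\ph)$, where $\Delta$ is the nearest-neighbour Laplacian. The massless sine-Gordon field with parameter $\beta>0$ and activity $z\ge0$ has the law
\begin{equation}\label{eq:nu}
\nu_{N,\beta,z}(d\ph)\propto\exp\Big[-\frac1\beta Q(\ph)+z\sum_{x\in\Lambda}\cos\ph(x)\Big]1_{\{0\le\bar\ph<2\pi\}}\,d\ph .
\end{equation}
We study its maximum, together with a renormalised coupling:
\[
M_N=\frac1{\sqrt{8\pi}}\max_{x\in\Lambda}\big(\ph(x)-\bar\ph\big),\qquad
\lambda_N(\beta,z)=\int\cos\bar\ph\;d\nu_{N,\beta,z}.
\]
The number $\lambda_N$ vanishes for $z=0$ and is non-increasing in $\beta$. It measures how much of the periodic potential is felt at the scale of the torus.

For $z=0$ and $\beta=8\pi$, the variable $M_N$ is the maximum of a Gaussian free field (GFF), and it is tight around
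\begin{equation}\label{eq:gff}
\frac1{\sqrt{2\pi}}\Big(2\log N-\frac34\log\log N\Big).
\end{equation}
The coefficient $3/4$ is expected to be shared by a large class of log-correlated fields \cite{CLD}. For the continuum massive sine-Gordon field with $\beta<6\pi$, normalised as $\ph/\sqrt\beta$ and with mesh $1/N$, this was confirmed by Bauerschmidt and Hofstetter \cite{BH}. Hofstetter \cite{H} then obtained the local extremal process and asked about the remaining range of $\beta$.

For $\beta<8\pi$ the interaction decays like a power of the length scale at short distances, so one expects \eqref{eq:gff} to persist. We treat the borderline case, in which the interaction decays only like the inverse of the number of scales. This happens in the continuum scaling at $\beta=8\pi$, and in the lattice model at its Kosterlitz--Thouless transition. Our first result locates the transition in terms of $\lambda_N$. Throughout, $N$ exceeds a fixed constant, and $a\asymp b$ means that $a/b$ lies between two positive constants.

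\begin{theorem}\label{thm:line}
There are $z_0,\lambda_0>0$ such that for every $z\in(0,z_0]$ there is $\beta_c(z)$, with $\beta_c(z)-8\pi\asymp z$, for which
\[
\lambda_N(\beta_c(z),z)\asymp\frac z{1+z\log N},\qquad
\liminf_{N\to\infty}\lambda_N(\beta,z)>\lambda_0\quad\text{for all }\beta<\beta_c(z).
\]
In particular, $\lambda_N(\beta,z)\to0$ if and only if $\beta\ge\beta_c(z)$.
\end{theorem}

A transition line at small activity was first constructed by Falco \cite{F1,F2}. The purpose of Theorem~\ref{thm:line} is to characterise $\beta_c$ without reference to a renormalisation scheme. The main result is the following.

\begin{theorem}\label{thm:main}
Let $(N,\beta,z)$ range over all triples with $0<z\le z_0$, $8\pi\le\beta\le\beta_c(z)$ and $\lambda_N(\beta,z)\le\lambda_0$. Then the laws under $\nu_{N,\beta,z}$ of
\[
M_N-\frac1{\sqrt{2\pi}}\Big(2\log N-\frac34\log\log N+\frac12\log\frac z{\lambda_N(\beta,z)}\Big)
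\]
form a tight family.
\end{theorem}

\begin{corollary}\label{cor}
\textup{(a)} Fix $z\in(0,z_0]$ and let $\beta=\beta_c(z)$. Then
\[
M_N-\frac1{\sqrt{2\pi}}\Big(2\log N-\frac14\log\log N\Big)\quad\text{is tight.}
\]
\textup{(b)} Fix $\lambda\in(0,\lambda_0]$ and let $\beta=8\pi$. For large $N$ there is $z_N\in(0,z_0]$ with $\lambda_N(8\pi,z_N)=\lambda$. For any such choice $z_N\asymp1/\log N$, and
\[
M_N-\frac1{\sqrt{2\pi}}\Big(2\log N-\frac54\log\log N\Big)\quad\text{is tight.}
\]
\end{corollary}

In (b) the condition $\lambda_N=\lambda$ keeps the interaction alive at the macroscopic scale. In both cases the leading order is that of the GFF but the second order is not. Hence neither field can be coupled to a GFF with the same leading order so that the difference is tight in the supremum norm. The approach of \cite{BH,H} therefore cannot extend to these cases.

The shift has a simple explanation. With the normalisation \eqref{eq:nu} near $\beta=8\pi$, the maximum is governed by the exponential $e^{\ph}$, and the interaction by $e^{\pm i\ph}$. A small change of the effective variance at one scale multiplies the expectations of these exponentials by reciprocal factors. The product of these factors over all scales can thus be read off from the flow of the activity, and it is of order $z/\lambda_N$.

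We prove tightness only, and not convergence in law. Large activities and the region $\beta>\beta_c(z)$ are not considered.

\section{Existing results and related work}

We review the closest literature and state the three known results on which the proof relies.

\subsection{Extreme values of log-correlated fields}

Tightness around \eqref{eq:gff} for the GFF is due to Bramson and Zeitouni \cite{BZ}. Convergence in law was proved in \cite{BDZ} and extended to general log-correlated Gaussian fields in \cite{DRZ}. Biskup and Louidor \cite{BL} identified the extremal process. Among non-Gaussian Euclidean fields, the same centring holds in \cite{BH,H} and for $P(\phi)_2$ models \cite{BGH}. For interface models see \cite{BW,WZ,W}. That a scale-dependent variance can change the second order is known for branching random walks \cite{FZ}. In hierarchical integer-valued models, Biskup and Huang \cite{BHu} found a second-order correction to the covariance at the critical point. We know of no earlier result on the second order of the maximum at a Kosterlitz--Thouless point or at $\beta=8\pi$.

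We use the method of first and second moments with a barrier, which goes back to Bramson \cite{Br}. As in \cite{Ki}, we discard the largest scales to make the second moment sharp. Fix $C_1$, and call a finite sequence $(b_l)$ a \emph{barrier} if $|b_k-b_l|\le C_1|k-l|^{1/10}$. The following is a special case of \cite[Lemmas 2.1 and 2.3, and the remarks after them]{BRZ}.

\begin{lemma}\label{lem:ballot}
Let $X$ be a centred Gaussian random walk with $X_0=0$ and fixed step variance. For every barrier $(b_l)_{0\le l\le\tau}$ and every $v\in\R$,
\[
\mathbb P\big(X_l\le b_l\text{ for }0<l<\tau,\ b_\tau-X_\tau\in[v,v+1)\big)\le C(1+|b_0|)(1+|v|)(1+\tau)^{-3/2}.
\]
If $b_0=v=0$ and $\tau$ is large, the probability is at least $c\tau^{-3/2}$.
\end{lemma}

\subsection{The sine-Gordon field near $\beta=8\pi$}

The flow near $8\pi$ was derived by Kosterlitz \cite{Ko}, and the existence of the rough phase was proved by Fr\"ohlich and Spencer \cite{FS}. Falco \cite{F1,F2} constructed the transition line at small activity and computed the logarithmic corrections to fractional charge correlations on it. Gaussian scaling limits of the discrete Gaussian model are obtained at high temperature in \cite{BPR}, and up to the roughening threshold in the preprint \cite{OA}. On the ultraviolet side, the range $\beta<8\pi$ is treated in \cite{DH,Pe,BRV,Ra}. At $\beta=8\pi$, perturbative renormalisability was shown in \cite{NP}, and a construction is given in the recent preprint \cite{Bh}. None of these results concerns the maximum.

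Our renormalisation group is of Brydges--Yau type \cite{BY,Bry}. The Gaussian regulators and the complex shift for charged terms are ideas from these works and from \cite{DH,F1,BPR}. We need estimates conditional on all scale increments at one or two points, so we set up the map from the beginning and use no estimate from these papers. We do use a correlation inequality.

\begin{lemma}\label{lem:mono}
For $z\ge0$, the function $\beta\mapsto\lambda_N(\beta,z)$ is non-increasing.
\end{lemma}

\begin{proof}
For a centred Gaussian measure weighted by $\exp(z\sum_x\cos\ph(x))$, Ginibre's inequality in the form of \cite{FP} states that $\cov(\cos(f,\ph),\cos(f',\ph))\ge0$ for all $f,f'$. On observables invariant under $\ph\mapsto\ph+2\pi$, the measure \eqref{eq:nu} is the limit of such measures as the variance of $\bar\ph$ diverges. Since $Q=\lim_{t\to0}t^{-2}\sum_{\{x,x'\}:x\sim x'}[1-\cos t(\ph(x)-\ph(x'))]$, we get $\partial_\beta\lambda_N=\beta^{-2}\cov(\cos\bar\ph,Q)\le0$.
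\end{proof}

\subsection{Finite range decomposition}

We use the decomposition of \cite{Ba}, cut so that all scales have the same variance. Distances are in the maximum norm.

\begin{lemma}\label{lem:frd}
There is an integer $\ell_0$ such that the following holds for all large integers $L$, with $\ell_j=\ell_0L^j$ and constants independent of $L$. There are functions $\Gamma_j$ on $\Z^2$, $j\ge1$, invariant under the lattice symmetries and vanishing for $|x|>\ell_j$, such that $\Gamma_j(0)=\sigma^2:=4\log L$ and
\begin{equation}\label{eq:frd}
\sum_{j\ge1}\hat\Gamma_j(p)=\frac{8\pi}{-\hat\Delta(p)},\qquad
0\le\hat\Gamma_j(p)\le C_k\frac{\ell_j^2\wedge|p|^{-2}}{(1+\ell_{j-1}|p|)^k}\quad\text{for all }k.
\end{equation}
\end{lemma}

\begin{proof}
Let $f\ge0$ be an even Schwartz function with $\hat f$ supported in $[-1,1]$ and $\int_0^\infty tf(t)dt=1$. Write $-\hat\Delta(p)=8\sin^2(\vartheta/2)$ and $P_t=\sum_{k\in\Z}f(t(\vartheta-2\pi k))$. By Poisson summation $P_t$ is a polynomial in $\hat\Delta$ of degree at most $t$. Moreover $\int_0^\infty tP_t\,dt=2/(-\hat\Delta)$. We have $tP_t\le C$ for $t\le1$. For $t\ge1$ we have $P_t\le C_k(1+t|p|)^{-k}$ and $\int P_t\,dp/(2\pi)^2=(\pi t^2)^{-1}+O(t^{-4})$. Put $\hat\Gamma_j=4\pi\int_{t_{j-1}}^{t_j}tP_t\,dt$, where $t_0=0$ and $t_j$ is chosen to make $\Gamma_j(0)=\sigma^2$. Then $t_j\asymp L^j$ for $j\ge1$, and the claims follow.
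\end{proof}

By \eqref{eq:frd}, $|\nabla^k\Gamma_j|\le C_k\ell_{j-1}^{-k}$ for $k\ge1$. Put $\Gamma_{i,m}=\sum_{i<l\le m}\Gamma_l$. For $0<|x|\le\ell_m$,
\begin{equation}\label{eq:Gamma}
Q(\Gamma_{i,m})=4\pi\sigma^2(m-i)+O(1),\qquad
e^{\Gamma_{0,m}(x)-\Gamma_{0,m}(0)}=\frac{c_*}{|x|_2^4}\Big(1+O\Big(\frac1{|x|^2}+\frac{|x|^2}{\ell_m^2}\Big)\Big)
\end{equation}
with $c_*>0$. The first formula holds because $\int\hat\Gamma_{i,m}(8\pi+\hat\Delta\hat\Gamma_{i,m})\,dp=O(1)$ by \eqref{eq:frd}. The second follows from the classical expansion $\frac1{2\pi}\log|x|_2+\text{const}+O(|x|^{-2})$ of the potential kernel and the bound on $\nabla^2\Gamma_l$ for $l>m$.

\section{Proof of the main theorems}

We first write the field as a sum over scales and integrate these out one at a time. Conditioning on the increments at a point turns this procedure into a product of random operators. The key estimate, Proposition~\ref{prop:barrier}, says that on barrier events the product behaves like a deterministic ratio of running activities. Theorem~\ref{thm:main} then follows from two moment computations. The estimates for a single step are proved in Appendix~\ref{app}.

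We fix absolute constants $\kappa$ (small) and $h$ (large). We then choose, in this order, $L$ large, $A$ large, $\delta$ small and $z_0$ small. In this section constants may depend on $L$ and $A$, but not on $\delta$ or $(N,\beta,z)$.

\subsection{Scale decomposition and the transition line: proof of Theorem \ref{thm:line}}

Define $n$ by $\ell_{n+1}\le N<\ell_{n+2}$. Under $\E$, let $\xi_1,\dots,\xi_n,\psi$ be independent centred Gaussian fields on $\Lambda$. The covariance of $\xi_l$ is $\Gamma_l$. The field $\psi$ has spatial average zero and Fourier multiplier $\sum_{l>n}\hat\Gamma_l$ at $p\ne0$. Let $\ph_n$ be $\psi$ plus an independent constant, uniform on $[0,2\pi)$, and let $\ph_j=\ph_n+\sum_{j<l\le n}\xi_l$. Put
\[
Z_0(\ph)=e^{-s_0Q(\ph)+z\sum_x\cos\ph(x)},\qquad s_0=\frac1\beta-\frac1{8\pi},\qquad Z_j(\ph)=\E Z_{j-1}(\ph+\xi_j).
\]
Let $\PP$ be the joint law of all these fields weighted by $Z_0(\ph_0)$. Under $\PP$ the field $\ph_0$, modulo global shifts in $2\pi\Z$, has the law \eqref{eq:nu}. The average $\bar\xi$ of $\xi_1+\dots+\xi_n$ is Gaussian with bounded variance and is independent of $\ph_0$ modulo $2\pi$. This is true under $\E$, and hence under $\PP$.

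A non-empty set $X\subseteq\Lambda$ is \emph{$j$-connected} if its points can be joined within $X$ by steps of length at most $10\ell_j$. Cut $\Z/N\Z$ into intervals of length $\ell_j$, the last one absorbing the remainder. Products of two intervals are \emph{$j$-blocks}. They have sides in $[\ell_j,2\ell_j)$, and the partitions are nested. Let $[X]_j$ be the union of the $j$-blocks meeting $X$. For a union $Y$ of $j$-blocks, $|Y|$ is the number of blocks, and $Y^+$ is $Y$ together with all $j$-blocks touching it, corners included. Define
\[
\|f\|_j=\max_{k\le2}\ell_j^k\|\nabla^kf\|_\infty,\qquad
\cS_j(V,\ph)=\sum_{k=1}^4\ell_j^{2k-2}\sum_{x\in V}|\nabla^k\ph(x)|^2 .
\]
On a $j$-block $B$, the Sobolev inequality gives $\ell_j|\nabla\ph|+\ell_j^2|\nabla^2\ph|\le C\cS_j(B,\ph)^{1/2}$.

An \emph{activity} at scale $j$ assigns a function $K(X,\ph)$ to each $j$-connected $X$. This function depends only on the field within distance $1$ of $X$, is invariant under $\ph\mapsto\ph+2\pi$, and is analytic on the fields $\ph+f$ with $\ph$ real and $f$ complex, $\|f\|_j<h$. Its norm is
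\begin{equation}\label{eq:norm}
\|K\|_j=\sup_Y\sup_{\ph\text{ real}}A^{|Y|}e^{-\kappa_j\cS_j(Y^+,\ph)}\sum_{X:[X]_j=Y}\|K(X)\|_{j,\ph},\qquad
\|F\|_{j,\ph}=\sup_{\|f\|_j<h}|F(\ph+f)|.
\end{equation}
Here $\kappa=\kappa_0\le\kappa_1\le\cdots$ are fixed in the appendix. We call $h$ the \emph{radius}. We shall represent $Z_j$ as
\begin{equation}\label{eq:rep}
Z_j(\ph)=e^{E_j-s_jQ(\ph)}\,\Xi_j(\ph),\qquad\Xi_j(\ph)=\sum_{X\subseteq\Lambda}\prod_{X'}K_j(X',\ph),
\end{equation}
where the product is over the $j$-connected components $X'$ of $X$, and
\[
K_j(X,\ph)=y_jL^{-2j}\sum_x1_{X=\{x\}}\cos\ph(x)+R_j(X,\ph),\qquad y_0=z.
\]
Finally, let
\[
g_j=\frac1{\delta^{-1}+j}+\frac1{\delta^{-1}+n-j},\qquad G_{i,j}=\Big(\sum_{i\le l\le j}g_l^2\Big)^{1/2}\le C\delta^{1/2}.
\]

\begin{proposition}\label{prop:flow}
There is a set of \emph{admissible} triples $(N,\beta,z)$ for which \eqref{eq:rep} holds at all scales $j\le n$, with $\kappa_j\le2\kappa$, $|E_{j+1}-E_j|\le CL^{2(n-j)}$ and
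\begin{gather}
0<y_j\le Cg_j,\qquad|s_j|\le Cy_j,\qquad\|R_j\|_j\le Cy_j^2,\qquad|s_{j+1}-s_j|\le Cy_j^2,\label{eq:flow1}\\
\log\frac{y_m}{y_i}=4\pi\sigma^2\sum_{i\le a<m}s_a+O(G_{i,m})\qquad(i\le m\le n).\label{eq:flow2}
\end{gather}
For $0<z\le z_0$ there is $\beta_c=\beta_c(z)$, with $\beta_c-8\pi\asymp z$, such that the following hold.
\begin{enumerate}
\item[(a)] $(N,\beta_c,z)$ is admissible for all $N$, and $y_n\asymp z/(1+zn)$.
\item[(b)] If $8\pi\le\beta<\beta_c$, then $(N,\beta,z)$ is not admissible for large $N$. Whenever it is not admissible, there is $\beta'\in(\beta,\beta_c]$ such that $(N,\beta',z)$ is admissible and has $y_n\ge c\delta$.
\item[(c)] If $(N,8\pi,z)$ is admissible, then $cn\le1/z\le C(n+1/y_n)$.
\end{enumerate}
\end{proposition}

The proof is in Section~\ref{app:flow}. We note two consequences for admissible triples. First,
\begin{equation}\label{eq:ylog}
|\log(y_k/y_l)|\le C\log(1+|k-l|).
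\end{equation}
Second, fix $r$ and let $j\ge n-r$. There are boundedly many $j$-blocks, so $|\Xi_j(\ph)|\le C_re^{2\kappa\cS_j(\Lambda,\ph)}$. By \eqref{eq:frd}, the form $\cS_j(\Lambda,\cdot)$ has operator norm at most an absolute constant, and trace at most $C_r$, relative to the covariance of $\ph_j$. Hence $\E e^{10\kappa\cS_j(\Lambda,\ph_j)}\le C_r$. For $j=n$ this gives
\begin{equation}\label{eq:top}
e^{-s_nQ(\ph_n)}\Xi_n(\ph_n)=1-s_nQ(\ph_n)+y_nL^{-2n}\sum_x\cos\ph_n(x)+O(y_n^2)\quad\text{in }L^1.
\end{equation}
It follows that the density $Z_j(\ph_j)/\E Z_0(\ph_0)$ of the scales above $j$ is bounded in $L^2$ by $C_r$. By the Sobolev inequality and the remark on $\bar\xi$,
\begin{equation}\label{eq:toptight}
\max_x|\ph_j(x)-\bar\ph_0|\ \text{ is tight under $\PP$, for $j\ge n-r$ and $r$ fixed.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:line}]
Consider an admissible triple. By \eqref{eq:top}, the $\PP$-mean of $\cos\bar\ph_n$ is $\frac12y_nL^{-2n}N^2e^{-\var\psi(0)/2}+O(y_n^2)$. Since $\bar\ph_n=\bar\ph_0-\bar\xi$, this mean also equals $e^{-\var\bar\xi/2}\lambda_N$. Therefore
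\begin{equation}\label{eq:lambda}
\lambda_N\asymp y_n.
\end{equation}
The first claim now follows from Proposition~\ref{prop:flow}(a). By (b) and Lemma~\ref{lem:mono}, a triple with $8\pi\le\beta\le\beta_c$ which is not admissible has $\lambda_N\ge c\delta=:2\lambda_0$. The remaining claims follow from (b) and Lemma~\ref{lem:mono}.
\end{proof}

In particular, all triples in Theorem~\ref{thm:main} are admissible. We assume admissibility for the rest of this section.

\subsection{Marked points and barrier estimates}

Fix $x\in\Lambda$. Let $\eta_l=\xi_l(x)$, and let $D_j=[\{x\}]_j^+$ be the \emph{core}, which consists of nine blocks. A \emph{marked activity} $H$ at scale $j$ is an activity supported on sets containing $D_j$. Define $\Xi_j[H]$ like $\Xi_j$, but sum only over $X\supseteq D_j$ and let the component containing $D_j$ carry $H$ in place of $K_j$. Put $Z_j[H]=e^{E_j-s_jQ}\Xi_j[H]$. We write $\one$ for the marked activity equal to $1$ on $D_j$ and to $0$ on all other sets.

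For a second point $x'$ we use primes. We define $Z_j[H,H',H'']$ by summing over $X\supseteq D_j\cup D_j'$. If the cores lie in different components, these carry $H$ and $H'$. Otherwise their common component carries $H''$. The \emph{size} of the triple is $\|H\|_j\|H'\|_j+\|H''\|_j$. The argument for \eqref{eq:top} gives
\begin{equation}\label{eq:last}
|\E Z_n[H](\ph_n)|\le C\|H\|_n\,\E Z_0(\ph_0),
\end{equation}
and the same bound for triples in terms of their size.

Conditioning on $\eta_l$ removes the fluctuation which would average out the dependence of $H$ on $\ph(x)$ modulo $2\pi$. We therefore keep track of this value. The \emph{pinned norm} is the seminorm obtained by restricting \eqref{eq:norm} to $\ph(x)=\omega$ and $f(x)=\upsilon$, where $\omega\in\R$ and $|\upsilon|$ is at most half the radius. When passing between scales we keep $\upsilon$ fixed and use pinning values related by
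\[
\omega_{l-1}=\omega_l+\eta_l .
\]
For $H''$ we pin at both points, and do so only if $|x-x'|\ge\ell_{j+1}$. We use two elementary operations.
\begin{itemize}
\item \emph{Unpinning.} If the radius is divided by a suitable absolute constant, the full norm is at most $C$ times the supremum of the pinned norms. To see this, write $f$ as a function vanishing at the marked points plus multiples of bump functions of width $\ell_j$, and apply Cauchy's formula in the coefficients of the bumps.
\item \emph{Insertion.} Let $F(\ph)$ be a bounded multiple of $\ph(x')-\ph(x)$ with $x'\in D_j$, or of a component of $\ell_j^k\nabla^k\ph(x')$ with $k\in\{1,2\}$ and $x'$ in the block of $x$. By the Sobolev inequality $\|e^FH\|_j\le C\|H\|_j$, if $\kappa_j$ is raised by $\kappa$ on the left.
\end{itemize}
No argument below uses more than three successive unpinnings or two insertions. All estimates hold uniformly for the resulting radii and for $\kappa_j\in[\kappa,4\kappa]$, so we suppress these changes from the notation.

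Let $\pi H=H(D_l,\omega_l+\upsilon)$ be the value of $H$ on the core at the constant field, and let $\Pi H=H-(\pi H)\one$. Then $\|\Pi\|\le2$ in the pinned norm. Put $w_l=\exp(C_0\kappa\eta_l^2/\sigma^2)$, where $C_0$ is an absolute constant. The next lemma is proved in Section~\ref{app:linear}.

\begin{lemma}\label{lem:step}
For $1\le l\le n$ there are linear maps $T_l=T_l^0+T_l^1$, depending on $\eta_l$, with
\[
\E\big[Z_{l-1}[H](\ph+\xi_l)\mid\eta_l\big]=Z_l[T_lH](\ph),\qquad
T_l^0H(U,\ph)=\sum_{X\cup D_l=U}\E[H(X,\ph+\xi_l)\mid\eta_l].
\]
They have the following properties.
\begin{enumerate}
\item[(a)] In pinned norms, $\|T_l^0\|\le Cw_l$, $\|T_l^1\|\le Cg_lw_l$ and $\|\Pi T_l^0\|+\|\Pi T_l\|\le L^{-3/4}w_l$.
\item[(b)] Up to an error of norm $Cg_l^2w_l$, the activity $T_l^1\one$ is a sum over the sites $x'$ within distance $10\ell_l$ of $D_l$. The term of $x'$ is supported on $D_l\cup\{x'\}$ and is the conditional expectation given $\eta_l$ of
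\[
y_{l-1}L^{2-2l}\cos(\ph+\xi_l)(x')\,1_{\mathrm{dist}(x',D_{l-1})>10\ell_{l-1}}-s_{l-1}\big[-\xi_l(x')\Delta\ph(x')+q_{x'}(\xi_l)-\E q_{x'}(\xi_l)\big],
\]
where $q_{x'}(\zeta)=\frac14\sum_{x''\sim x'}(\zeta(x'')-\zeta(x'))^2$.
\item[(c)] There are marked activities $V_j$ with $Z_j[V_j]=Z_j$, $\E T_jV_{j-1}=V_j$ and $\|V_j-\one\|_j\le Cg_j$. Also $Z_0=Z_0[V_0,V_0',V_0'']$ with $\|V_0''\|_0\le C2^{-|x-x'|/\ell_0}$.
\item[(d)] If $|x-x'|\ge\ell_{l+1}$, integration over $\xi_l$ given $(\eta_l,\eta_l')$ maps a triple $(H,H',H'')$ to $(T_lH,T_l'H',\tilde H'')$, where in pinned norms
\[
\|\tilde H''\|\le C2^{-|x-x'|/\ell_l}w_lw_l'\big(\|H\|\|H'\|+\|H''\|\big).
\]
For arbitrary $x,x'$, integration over $\xi_l$, with or without a factor $e^{2|\eta_l|+2|\eta_l'|}$, maps triples to triples and multiplies the size by at most $C$.
\end{enumerate}
\end{lemma}

Write $T_{i,j}=T_j\cdots T_{i+1}$. Fix $0\le i\le m\le j\le n$, a barrier $(b_l)_{i\le l\le m}$ with $b_m\ge0$, and $v\in\R$. With $\tau=m-i$, define
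\begin{gather}
X_l=\sum_{l<k\le m}(\eta_k-\sigma^2),\qquad\cB=\{X_l\le b_l\text{ for }i<l<m,\ b_i-X_i\in[v,v+1)\},\label{eq:B}\\
\fp(\cB)=\frac{y_i}{y_m}\,L^{-2\tau}e^{v-b_i}\,\frac{(1+b_m)(1+|v|)}{(1+\tau)^{3/2}}.\notag
\end{gather}
Without the factor $y_i/y_m$, this is the usual Gaussian bound for the probability of $\cB$. For a marked activity $H$ at scale $i$ and a pinning $(\omega_j,\upsilon)$ at scale $j$, let
\[
\Theta=\sum_{l=i}^j\Big(\prod_{l<k\le j}\frac{w_k}L\Big)\|T_{i,l}H\|_{l,\mathrm{pinned}}.
\]

\begin{proposition}\label{prop:barrier}
\textup{(a)} Uniformly in the pinning, $\E[1_\cB\Theta]\le C\fp(\cB)\|H\|_i$. Hence, after unpinning,
\[
\big\|\E[1_\cB T_{i,j}H]\big\|_j\le C\fp(\cB)\|H\|_i,\qquad\|\E T_{i,j}H\|_j\le C\|H\|_i.
\]
\textup{(b)} Let $r$ be large, $n\ge4r$, $(i,m,j)=(0,n-2r,n-r)$ and $b_m=v=0$. Then there is a number $P_x\asymp\fp(\cB)$ such that
\[
\big\|\E[1_\cB T_{0,j}V_0]-P_xV_j\big\|_j\le Cr^{-1/8}P_x.
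\]
\end{proposition}

The second bound in (a) is the case $\tau=b_m=v=0$ of the first. We postpone the proof to Section~\ref{sec:product}, and first record the two-point version.

\begin{lemma}\label{lem:two}
Let $|x-x'|\ge\ell_{j+1}$, and let $\cB,\cB'$ be events of the form \eqref{eq:B} at $x,x'$, with $i=0$ and $m\le j$. Integrating $1_\cB1_{\cB'}Z_0$ over $\xi_1,\dots,\xi_j$ gives $Z_j[H,H',H'']$, where
\[
H=\E[1_\cB T_{0,j}V_0],\qquad H'=\E[1_{\cB'}T'_{0,j}V_0'],\qquad\|H''\|_j\le C2^{-|x-x'|/\ell_j}\fp(\cB)\fp(\cB').
\]
\end{lemma}

\begin{proof}
Iterate Lemma~\ref{lem:step}(d). The products $\prod_{l<k<j}CL^22^{-|x-x'|/\ell_k}$ are bounded uniformly in $l$. So, given the increments at both points, the third activity has pinned norm at most $C2^{-|x-x'|/\ell_j}\Theta\Theta'$. Up to scale $j$ the increments at $x$ are independent of those at $x'$. Now apply Proposition~\ref{prop:barrier}(a) at each point and unpin.
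\end{proof}

\subsection{Tightness of the maximum: proof of Theorem \ref{thm:main}}

We have $n\sigma^2=4\log N+O(1)$ and $y_0=z$. By \eqref{eq:lambda}, it suffices to show that $\max\ph_0-\bar\ph_0$ is tight around
\[
\mathfrak m=n\sigma^2-\tfrac32\log(1+n)+\log(y_0/y_n).
\]

\begin{proof}[Upper bound]
Let $u\ge1$, define $X_l(x)$ by \eqref{eq:B} with $m=n$, and put
\[
b_j=u+\log(y_j/y_n)-\tfrac32\log(1+n-j)+2\log(1+j\wedge(n-j)).
\]
By \eqref{eq:ylog} this is a barrier, for a suitable $C_1$. Suppose that $\max X_0>b_0$ and $\osc\psi\le u/4$. Let $j<n$ be the largest index with $\max X_j>b_j$, and let $B$ be a $j$-block in which this maximum is attained. Fix in advance a site $x_B$ in every block. Then $X_l(x_B)\le b_l$ for $l>j$, and $b_j-X_j(x_B)\le\osc_B\ph_j+u/4$. Thus, for some $v\in\Z$, the event $\cB$ occurs at $x_B$ with $i=j$, and
\[
1\le e^{u/2-2v_+}e^{2\osc_B\ph_j}.
\]
In two dimensions, $\osc_B\ph$ is at most a constant times the average over $B$ of $\ell_j|\nabla\ph|+\ell_j^2|\nabla^2\ph|$. By Jensen's inequality, $e^{2\osc_B\ph}$ is at most a constant times an average of insertions $e^{F(\ph)}$. Apply Proposition~\ref{prop:barrier}(a) to $H=e^FV_j$, and then \eqref{eq:last}. There are at most $CL^{2(n-j)}$ blocks, so
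\begin{align*}
\PP(\max X_0>b_0,\ \osc\psi\le u/4)
&\le C(1+u)e^{u/2}\sum_{j<n}\frac{y_j}{y_n}\frac{e^{-b_j}}{(1+n-j)^{3/2}}\sum_{v\in\Z}(1+|v|)e^{-|v|}\\
&\le C(1+u)e^{-u/2}.
\end{align*}
Finally $\ph_0=X_0+n\sigma^2+\ph_n$ and $n\sigma^2+b_0=\mathfrak m+u$. The upper bound follows from \eqref{eq:toptight}.
\end{proof}

For the lower bound fix a large $r$. By \eqref{eq:toptight} with $j=0$, we may assume $n\ge4r$. From now on $X_l(x)$ is defined with $m=n-2r$, and
\[
b_0=\log(y_0/y_m)-\tfrac32\log m,\qquad b_l=(1-l/m)b_0-d_l^{1/10},\qquad d_l=l\wedge(m-l).
\]
This is a barrier, since $|b_0|\le C\log m$. Let $\cA_x$ be the event \eqref{eq:B} at $x$ with $i=0$ and $v=0$. Then $\fp(\cA_x)\asymp L^{-2m}$. Use Proposition~\ref{prop:barrier}(b), and propagate the error with part (a). For $n-r\le j\le n$ this gives
\begin{equation}\label{eq:first}
\big\|\E[1_{\cA_x}T_{0,j}V_0]-P_xV_j\big\|_j\le Cr^{-1/8}P_x,\qquad\PP(\cA_x)=P_x(1+O(r^{-1/8}))\asymp L^{-2m}.
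\end{equation}

\begin{lemma}\label{lem:pairs}
Let $\ell_{k+1}\le|x-x'|<\ell_{k+2}$ with $k\ge0$, and let $2\le r'\le r/2$.
\begin{enumerate}
\item[(a)] If $k>n-r'$, then $\PP(\cA_x\cap\cA_{x'})\le\PP(\cA_x)\PP(\cA_{x'})\big[1+C^{r'}(r^{-1/8}+2^{-L^{r'}})\big]$.
\item[(b)] If $k\le n-2$, then $\PP(\cA_x\cap\cA_{x'})\le CL^{-2m-2k_1}\exp(-\frac12d_{k_1}^{1/10})$, where $k_1=k\wedge m$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Apply Lemma~\ref{lem:two} at $j=n-2r'$, once to $\cA_x,\cA_{x'}$ and once to the sure events. By \eqref{eq:first}, the first outcome differs from $P_xP_{x'}$ times the second by three triples, each of size at most $CP_xP_{x'}(r^{-1/8}+2^{-L^{r'}})$. The second outcome is $Z_j$. The remaining $2r'$ steps and \eqref{eq:last} cost a factor $C^{r'}$.

(b) Let $k_2=(k+2)\wedge m$. Decompose $\cA_x\cap\cA_{x'}$ according to the integer parts $u,u',v\ge0$ of
\[
b_{k_1}-X_{k_1}(x),\qquad b_{k_1}-X_{k_1}(x'),\qquad b_{k_2}-X_{k_2}(x).
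\]
The walk $X_l(x)-X_{k_1}(x)$, $l\le k_1$, then stays below the barrier $b_l-b_{k_1}+u+1$ and ends within distance $2$ of it. The same holds at $x'$ with $u'$. The walk $X_l(x)$, $l\ge k_2$, stays below $b_l$ and ends at depth in $[v,v+1)$. These three events involve different increments. We bound the indicator of the piece $(u,u',v)$ by the product of their indicators times
\[
Ce^{-2|u-v|-2|u'-v|}\;e^{2|X_{k_2}(x')-X_{k_2}(x)|}\prod_{k<l\le k+2}e^{2|\eta_l|+2|\eta_l'|},
\]
which is at least $1$ on that piece. If $k+2\ge m$, the middle factor equals $1$. Otherwise it is at most $\sum_\pm e^{\pm F(\ph_{k+2})}e^{\mp F(\ph_m)}$, where $F(\ph)=2(\ph(x')-\ph(x))$.

Use Lemma~\ref{lem:two} and Proposition~\ref{prop:barrier}(a) up to scale $k$, and the last part of Lemma~\ref{lem:step}(d) for the next two steps. At scale $k+2$ we have $x'\in D_{k+2}$, so only the third activity contributes, and it is a marked activity at $x$. If $k+2<m$, make the first insertion, apply Proposition~\ref{prop:barrier}(a) up to scale $m$, and make the second insertion. In all cases, finish with the bound on $\E T_{i,n}$ and \eqref{eq:last}.

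The result is a constant times $e^{-2|u-v|-2|u'-v|}$ times the product of the three values of $\fp$. Its dependence on $u,u',v$ is
\[
(2+u)(2+u')(1+v)\,e^{v-u-u'-2|u-v|-2|u'-v|},
\]
which is summable. Using $e^{-b_0}=m^{3/2}y_m/y_0$, we obtain
\[
\PP(\cA_x\cap\cA_{x'})\le CL^{-2m-2k_1}\,e^{b_{k_1}}\,\frac{y_m}{y_{k_1}}\,\frac{m^3}{(1+k_1)^3(1+m-k_1)^{3/2}}.
\]
Let $d=d_{k_1}$, and note that $|b_0|d/m\le C\log(2+d)$. If $k_1\ge m/2$, then $e^{b_{k_1}}\le(2+d)^Ce^{-d^{1/10}}$ and $y_m/y_{k_1}\le(2+d)^C$. If $k_1<m/2$, then $e^{b_{k_1}}\le(2+d)^Ce^{-d^{1/10}}m^{-3/2}y_0/y_m$ and $y_0/y_{k_1}\le(2+d)^C$. In both cases the powers of $m$ cancel, and the claim follows.
\end{proof}

\begin{proof}[Lower bound]
Let $\cN=\sum_x1_{\cA_x}$. By \eqref{eq:first}, its $\PP$-mean is of order $L^{4r}$. There are at most $CL^{2n+2k}$ pairs with a given $k$. The pairs with $|x-x'|<\ell_1$ or $k\le m$ therefore contribute at most $CL^{4r}$ to the second moment. Those with $m<k\le n-r'$ contribute at most $CL^{8r-2r'}$. Chebyshev's inequality and Lemma~\ref{lem:pairs}(a) give
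\[
\PP(\cN=0)\le CL^{-4r}+CL^{-2r'}+C^{r'}\big(r^{-1/8}+2^{-L^{r'}}\big).
\]
This is as small as we like if first $r'$ and then $r$ is large. On $\cA_x$ we have $\ph_0(x)-\ph_m(x)\ge m\sigma^2+b_0-1\ge\mathfrak m-C_r$. The lower bound follows from \eqref{eq:toptight}, and Theorem~\ref{thm:main} is proved.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
In (a), $z/\lambda_N\asymp\log N$ by Theorem~\ref{thm:line}. In (b), $z_N$ exists by continuity, since $\lambda_N(8\pi,0)=0$ and $\lambda_N(8\pi,z_0)>\lambda_0$ for large $N$. Proposition~\ref{prop:flow}(c) and \eqref{eq:lambda} give $z_N\asymp1/\log N$, with constants depending on $\lambda$. Now apply Theorem~\ref{thm:main}.
\end{proof}

\subsection{Products of random operators: proof of Proposition \ref{prop:barrier}}\label{sec:product}

The perturbations $T_l^1$ have size $g_l$. This sequence is not summable uniformly in $n$, but its square is. We show that the means of the perturbations produce the factor $y_i/y_m$, and that their fluctuations stay bounded even on a barrier event.

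All norms in this section are pinned. Let $\QQ$ be the law under which $\eta_{i+1},\dots,\eta_j$ are independent Gaussians with variance $\sigma^2$ and means $\sigma^21_{l\le m}$. Then
\begin{equation}\label{eq:tilt}
\E[\,\cdot\,]=L^{-2\tau}\QQ[e^{-X_i}\,\cdot\,].
\end{equation}
We write $\|\cdot\|_{L^4}$ for the $L^4(\QQ)$ norm of a number, of a pinned norm, or of an operator norm. Let $\cG_l=\sigma(\eta_{l+1},\dots,\eta_j)$, so that $\omega_l$ is $\cG_l$-measurable. Every bound below for a quantity built from the scales in $(k,l]$ holds conditionally on $\cG_l$, uniformly in $\omega_l$. Consequently, $L^4$ bounds for factors belonging to disjoint ranges of scales multiply.

Put $\theta=L^{-1/2}$. Since $\kappa$ is small, $\|w_l\|_{L^4}\le L^{1/4}$, and so $\|\Pi T_l\|_{L^4}\le\theta$. The law of $\eta_l$ modulo $2\pi$ has density $1+O(L^{-2})$ with respect to the uniform law. Hence, for $k<l$, the law of $\omega_k$ modulo $2\pi$ given $\cG_l$ is within $\theta^{l-k}$ of uniform in total variation. Let $\mu_{k,l}=y_{k\wedge m}/y_{l\wedge m}$. Both $g$ and $\mu$ change by a factor $1+O(\delta)$ when an index changes by one.

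\begin{lemma}\label{lem:product}
For $i\le k\le l\le j$,
\begin{gather*}
\|T_{k,l}\one-\mu_{k,l}\one\|_{L^4}\le CG_{k,l}\mu_{k,l},\\
\|T_{k,l}\|_{L^4}\le C\mu_{k,l},\qquad\|\Pi T_{k,l}\|_{L^4}\le C(g_l+2^{k-l})\mu_{k,l}.
\end{gather*}
\end{lemma}

\begin{proof}
It suffices to treat $(k,l)=(i,j)$, since $i\le m\le j$ are arbitrary.

\emph{Renewal structure.} Put $e_{a,a+1}=T_{a+1}^1\one$ and $e_{a,l}=T_l\Pi e_{a,l-1}$ for $l>a+1$. Then $\|e_{a,l}\|_{L^4}\le Cg_a\theta^{l-a}$. Let $\gamma(a,l)=\pi e_{a,l}$ and $c_{k,l}=\pi T_{k,l}\one$. Since $T_l^0\one=\one$, induction on $l$ gives
\begin{equation}\label{eq:renewal}
T_{k,l}\one=c_{k,l-1}\one+\sum_{k\le a<l}c_{k,a}e_{a,l}.
\end{equation}
Thus $c_{k,l}$ is the sum, over all families of disjoint intervals $(a,a']\subseteq(k,l]$, of $\prod\gamma(a,a')$. Write $c_k=c_{k,j}$ and $\mu_k=\mu_{k,j}$. Decomposing according to the lowest interval gives
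\begin{equation}\label{eq:back}
c_k=1+\sum_{k\le a<l\le j}\gamma(a,l)c_l.
\end{equation}

\emph{Means.} The variable $\gamma(a,l)$ is a function of $\omega_l$ modulo $2\pi$ and of $\eta_{a+1},\dots,\eta_l$. Let $\bar\gamma(a,l)$ be its mean when $\omega_l$ is uniform. We can compute all these means at once by making $\omega_j$ uniform.

Fix $a\le j-2$. In $\sum_{a<l\le j}\gamma(a,l)$, replace $e_{a,a+1}$ by the expression $e$ of Lemma~\ref{lem:step}(b), and every later $T_l$ by $T_l^0$. The error is $O(g_a^2)$ in $L^4$. The sum then telescopes to $\pi T_j^0\cdots T_{a+2}^0e$. This is the conditional expectation of the sum of all terms of $e$ at $\ph=\omega_j+\upsilon+\xi_{a+2}+\dots+\xi_j$. The cosines vanish on averaging over $\omega_j$. Averaging $\eta_l$ under $\QQ$ shifts $\xi_l$ by $\Gamma_l(\cdot-x)$ if $l\le m$, and leaves it centred otherwise. Therefore
\[
\sum_{a<l\le j}\bar\gamma(a,l)=-s_a\big[Q(\Gamma_{a,m})-Q(\Gamma_{a+1,m})\big]1_{a<m}+O(g_a^2).
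\]
Put $\gamma_l=\sum_{i\le a<l}\gamma(a,l)$, define $\bar\gamma_l$ likewise, and let $G=G_{i,j}$. Summation by parts with \eqref{eq:Gamma}, \eqref{eq:flow1} and \eqref{eq:flow2} yields
\[
\tilde\mu_k:=\prod_{k<l\le j}(1+\bar\gamma_l)=\exp\Big(-4\pi\sigma^2\sum_{k\le a<m}s_a+O(G)\Big)=\mu_k(1+O(G)).
\]

\emph{Fluctuations.} We prove $\|c_i-\mu_i\|_{L^4}\le CG\mu_i$ by induction on $j-i$. As $\delta$ is small, the induction hypothesis gives $\|c_k\|_{L^4}\le2\mu_k$ for $k>i$, and this is all we use. Let $\hat c_k=1+\sum_{l>k}\gamma_lc_l$. By \eqref{eq:back}, $\hat c_i=c_i$, and both $\hat c_k-c_k$ and $c_k-c_{k+1}$ are $O(g_k\mu_k)$ in $L^4$. Moreover
\[
\hat c_{k-1}=(1+\bar\gamma_k)\hat c_k+(\gamma_k-\bar\gamma_k)c_k+\bar\gamma_k(c_k-\hat c_k).
\]
Dividing by $\tilde\mu_{k-1}$ and summing gives
\begin{equation}\label{eq:fluct}
\frac{c_i}{\tilde\mu_i}=1+\sum_{i<k\le j}\frac{(\gamma_k-\bar\gamma_k)c_k}{\tilde\mu_{k-1}}+O(G^2)\quad\text{in }L^4.
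\end{equation}

We estimate the sum by the usual martingale decomposition for mixing sequences. Let $\partial_t=\QQ[\,\cdot\mid\cG_{t-1}]-\QQ[\,\cdot\mid\cG_t]$. Then $\gamma_k-\bar\gamma_k=\sum_{i<t\le j}\partial_t\gamma_k+O(g_k\theta^{j-k})$, and the last term contributes $O(g_j)$ to \eqref{eq:fluct}.

If $t\le k$, only the $\gamma(a,k)$ with $a<t$ contribute to $\partial_t\gamma_k$. So its $L^4$ norm given $\cG_k$ is at most $Cg_k\theta^{k-t}$. If $t>k$, then $|\partial_t\gamma_k|\le Cg_k\theta^{t-k}$ by the mixing of $\omega$. In this case we replace $c_k$ by $c_t$. Since $\|c_k-c_t\|_{L^4}\le C2^{t-k}g_k\mu_k$, the total cost is $O(G^2)$.

For fixed $t-k$, the variables $c_{k\vee t}\,\partial_t\gamma_k/\tilde\mu_{k-1}$ are martingale differences as $k$ decreases. By Burkholder's inequality their sum is $O(\theta^{|t-k|}2^{|t-k|}G)$ in $L^4$. Summing over $t-k$ closes the induction.

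\emph{Conclusion.} The bound on $c_{i,a}$ for $a\le j$ and \eqref{eq:renewal} give $\|\Pi T_{i,j}\one\|_{L^4}\le Cg_j\mu_i$. This proves the first claim. For general $H$, put $H_i=\Pi H$ and $H_l=\Pi T_lH_{l-1}$. Then
\[
T_{i,j}H=(\pi H)T_{i,j}\one+\sum_{i<l\le j}(\pi T_lH_{l-1})T_{l,j}\one+H_j.
\]
The map $H\mapsto H_l$ has norm at most $2\theta^{l-i}$ in $L^4$, and the other two claims follow.
\end{proof}

The event $\cB$ has small probability, so H\"older's inequality alone does not transfer these bounds to it. We use in addition that the fluctuations come mainly from the two ends of $[i,m]$. For $1\le t\le\tau/4$, let $\cF_t$ be generated by $\omega_{i+t}$ modulo $2\pi$ and by the $\eta_l$ with $l\le i+t$ or $l>m-t$. For $t>\tau/4$, let $\cF_t=\cG_i$. This is a filtration. Call a random variable $Y$ \emph{localised} if for every $t\ge1$ it is within $Ct^{-1/2}$, in $L^4$, of an $\cF_t$-measurable variable $Y_t$. Put $p=(1+b_m)(1+|v|)(1+\tau)^{-3/2}$.

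\begin{lemma}\label{lem:local}
If $Y\ge0$ is localised and $\|Y\|_{L^4}\le\epsilon\le C$, then $\QQ[1_\cB Y]\le Cp\,\epsilon^{1/4}$.
\end{lemma}

\begin{proof}
We claim that $\|\QQ(\cB\mid\cF_t)\|_{L^{4/3}}\le Cp\,t^{3/8}$. By Lemma~\ref{lem:ballot}, $\QQ(\cB)\le Cp$. For $t>\tau/4$ the claim follows, because $p^{3/4}\le p(1+\tau)^{3/8}$.

Let $t\le\tau/4$. Conditioning on $\cF_t$ changes the law of $(\eta_l)_{i+t+1<l\le m-t}$ by a bounded density. Given these variables too, $\eta_{i+t+1}$ is a Gaussian restricted to a coset of $2\pi\Z$, so it has uniformly Gaussian tails. Sum over its integer part and apply Lemma~\ref{lem:ballot} to the middle part of the walk. This gives
\[
\QQ(\cB\mid\cF_t)\le C\tau^{-3/2}\big(b_m+t^{1/10}+|X_{m-t}|\big)\big(|v|+t^{1/10}+|X_i-X_{i+t}|\big).
\]
The right side has $L^4$ norm at most $Cpt$. Interpolation with the $L^1$ bound gives $Cp\,t^{1/3}$ in $L^{4/3}$, which proves the claim.

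Now let $t_0=\lceil\epsilon^{-2}\rceil$ and write $Y=Y_{t_0}+\sum_t(Y_{2t}-Y_t)$, where $t=t_0,2t_0,4t_0,\dots$. H\"older's inequality gives $\QQ[1_\cB Y]\le Cp\sum_tt^{3/8-1/2}\le Cp\,\epsilon^{1/4}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:barrier}]
Let $\|H\|_i\le C$ and $\mu=y_i/y_m$. For $t\le\tau/4$ we have $g_{i+t}+G_{i+t,m-t}\le Ct^{-1/2}$. Hence, for $m-t\le l\le j$, Lemma~\ref{lem:product} gives
\begin{equation}\label{eq:approx}
\big\|T_{i,l}H-\mu_{i+t,m-t}\,(\pi T_{i,i+t}H)\,T_{m-t,l}\one\big\|_{L^4}\le Ct^{-1/2}\mu_{i,l}.
\end{equation}
The subtracted term is $\cF_t$-measurable.

(a) By Lemma~\ref{lem:product}, $\|\Theta\|_{L^4}\le C\mu$, and the terms of $\Theta$ with $l<m-t$ contribute at most $C2^{-t}\mu$. By \eqref{eq:approx}, $\Theta/\mu$ is localised. Lemma~\ref{lem:local} and \eqref{eq:tilt} give the claim.

(b) Let $S=\pi T_{0,m}V_0$. By \eqref{eq:approx}, the variables
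\[
Y=|S/\mu-1|,\qquad Y'=\|T_{0,j}V_0-S\one\|/\mu
\]
are localised. By Lemmas~\ref{lem:step}(c) and~\ref{lem:product}, $\|Y\|_{L^4}\le C\delta^{1/2}$ and $\|Y'\|_{L^4}\le C(G_{m,j}+2^{-m})\le Cr^{-1/2}$. Lemma~\ref{lem:local} and \eqref{eq:tilt} therefore give
\[
\E[1_\cB T_{0,j}V_0]=\E[1_\cB S]\,\one+O(r^{-1/8}\fp(\cB)),\qquad\E[1_\cB S]=\mu\E1_\cB+O(\delta^{1/8}\fp(\cB)).
\]
By Lemma~\ref{lem:ballot}, $\mu\E1_\cB\asymp\fp(\cB)$.

It remains to remove the dependence of $\E[1_\cB S]$ on the pinning. The variable $\E[1_\cB S\mid\cG_m]$ is a periodic analytic function of $\omega_m+\upsilon$, and it is bounded by $C\fp(\cB)$ by part (a). Its average $P_x$ over a period is real and does not depend on $\upsilon$. By the mixing of $\omega$, $\E[1_\cB S]=P_x+O(\theta^r\fp(\cB))$. Thus $P_x\asymp\fp(\cB)$ for small $\delta$ and large $r$. Unpin and use $\|V_j-\one\|_j\le C/r$.
\end{proof}

\appendix
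\section{The renormalisation group map}\label{app}

In Sections~\ref{app:def}--\ref{app:linear}, $C$ is an absolute constant, and $C_A$ may depend on $L$ and $A$. We fix $j<n$ and write $\ell=\ell_j$, $\ell'=\ell_{j+1}$ and $\zeta=\xi_{j+1}$. We drop the index $j$ from $s,y,R,K$, put $\epsilon=|s|+|y|+\|R\|_j$, and assume $\kappa_j\in[\kappa,4\kappa]$. The activity $R$ is real on real fields, even in $\ph$, and covariant under all lattice symmetries, including translations. The map will preserve these properties.

\subsection{Definition of one step}\label{app:def}

We start from $K_0(X,\ph)=\prod_{x\in X}(e^{z\cos\ph(x)}-1)$ and $E_0=0$. Then \eqref{eq:rep} holds for $j=0$. In norm, $R_0$ is $z^2$ times a bounded activity, plus $O(z^3)$.

Call a $j$-connected set \emph{small} if its diameter is at most $1000\ell$, and \emph{large} otherwise. Let $\bar R(X,\ph)=\E R(X,\ph+\zeta)$. Expand $R=\sum_{q\in\Z}R_q$ in Fourier modes of the constant shift, so that $R_q(X,\ph+c)=e^{iqc}R_q(X,\ph)$, and likewise for $\bar R$. This identity extends $R_q$ to all complex constant shifts. For small $X$ put
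\[
\Loc(X,\ph)=\bar R_0(X,0)+\frac1{\#X}\sum_{x\in X}\Big[2\bar R_1(X,0)\cos\ph(x)+\frac18\sum_{\mathsf l}D^2\bar R_0(X,0)(\mathsf l,\mathsf l)\Big].
\]
Here the subscripts are charges, and $\mathsf l$ runs over the four affine functions which agree with $\ph-\ph(x)$ at $x$, at one horizontal neighbour and at one vertical neighbour. For large $X$ put $\Loc=0$. By symmetry there are numbers $\dot E,\dot s,\dot y$, linear in $R$, such that
\[
\sum_X\Loc(X,\ph)=\dot E-\dot sQ(\ph)+\dot yL^{-2j-2}\sum_x\cos\ph(x).
\]
For small $Y$ define
\[
J(Y)=-\Loc(Y,\ph)+\sum_x1_{Y=\{x\}}\Big(\dot yL^{-2j-2}\cos\ph(x)-s\big[-\zeta(x)\Delta\ph(x)+q_x(\zeta)-\E q_x(\zeta)\big]\Big).
\]
Set $s_{j+1}=s+\dot s$, $y_{j+1}=y+\dot y$ and $E_{j+1}=E_j+\dot E-s\E Q(\zeta)$. Then
\[
e^{E_j-sQ(\ph+\zeta)}=e^{E_{j+1}-s_{j+1}Q(\ph)}\sum_\cY\prod_{Y\in\cY}(e^{J(Y)}-1),
\]
where $\cY$ runs over all collections of small sets.

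Let $D$ be empty, or the union of one or two cores at scale $j+1$. For $(j+1)$-connected $U$ and complex $t$ put
\begin{equation}\label{eq:I}
I_t(U,\ph,\zeta)=\sum_{X\cup\bigcup\cY\cup D=U}\ \prod_{X'}tK(X',\ph+\zeta)\prod_{Y\in\cY}(e^{tJ(Y)}-1).
\end{equation}
We also allow the variants in which $X$ must contain the corresponding cores at scale $j$, and the components containing them carry marked activities in place of $tK$. Let $\mathfrak h$ denote the norm of the marked activity, or the size of the triple, or $1$ if there is none.

The restrictions of $\zeta$ to the $1$-neighbourhoods of distinct $(j+1)$-connected components are independent. So \eqref{eq:rep} holds at scale $j+1$ with $K_{j+1}=\E I_1$, taken with $D=\emptyset$. The part of $K_{j+1}$ linear in $t$ is the cosine term with coefficient $y_{j+1}$, plus
\[
\cL R=\bar R-\Loc .
\]
Observe that $K_{j+1}(U)$ involves only the couplings and the activities of subsets of $U$. By induction, the sequence $(s_j,y_j)$ does not depend on $N$.

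\subsection{Bounds on the nonlinear terms}

\emph{Geometry.} Let $X$ be $j$-connected, with $|[X]_j|=k$. There are at most $C^k$ possible sets $[X]_j$ containing a given block, and $X$ has diameter at most $12k\ell$. Tour the $k$ blocks along a spanning tree and cut the tour into pieces of $\lfloor L/20\rfloor$ blocks. Each piece meets at most four $(j+1)$-blocks. Hence
\begin{equation}\label{eq:geom}
|[X]_{j+1}|\le4+k/4,\qquad\text{and}\qquad|[X]_{j+1}|+9\le k/2\ \text{ if $X$ is large.}
\end{equation}

\emph{Regulators.} Let $W$ be a union of $(j+1)$-blocks, and let $V$ be its $2\ell$-neighbourhood. Let $\chi\colon\Lambda\to[0,1]$ be $C/\ell'$-Lipschitz, equal to $0$ within distance $\ell'/8$ of $W$ and to $1$ beyond distance $\ell'/4$. Let $\cH_j$ be the part of $\cS_j$ with $k\ge2$, and put
\[
\cM=\sum_{W^+}\chi^2|\nabla\ph|^2+\cH_{j+1}(W^+,\ph),\qquad\cZ=\ell'^{-2}\sum_{W^+}\zeta^2+\cS_j(W^+,\zeta).
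\]
We claim that
\begin{equation}\label{eq:reg}
\cS_j(V,\ph+\zeta)\le\cS_{j+1}(W^+,\ph)-\tfrac34\cM+C\cZ,\qquad\sum_{W^+}|\nabla\ph|^2\le C|W|^2\cM.
\end{equation}

For the first bound, use $1_V\le1-\chi^2$ in the gradient term and expand the square. The $\ph$-part is $\cS_{j+1}(W^+,\ph)-\cM$. In the cross term sum by parts. The gradient of $\chi^2$ along an edge is at most $C/\ell'$ times the sum of the values of $\chi$ at its ends, so the cross term is at most $\cM/8+C\cZ$. Finally, $\cH_j(V,\ph+\zeta)\le2L^{-2}\cM+2\cZ$.

For the second bound, note that $\chi=1$ on the central part of each block of $W^+\setminus W$. The oscillation of $\ell'\nabla\ph$ on two adjacent blocks is at most $C$ times the square root of $\cH_{j+1}$ on these blocks. Following a path of blocks to $W^+\setminus W$ gives $\sup_{W^+}|\ell'\nabla\ph|^2\le C|W|\cM$. If $W=\Lambda$, use $\sum\nabla\ph=0$ instead.

\emph{Gaussian integrals.} By \eqref{eq:frd}, relative to the covariance of $\zeta$ the form $\cZ$ has operator norm at most $C$ and trace at most $CL^2|W|$. For small $X$, the form $\cS_j([X]_j^+,\zeta)$ has trace at most $C$. We choose $\kappa$ so small that, for each of the absolute constants $C$ that occur in the exponents below,
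\begin{equation}\label{eq:gauss}
\E e^{C\kappa\cZ}\le e^{L^2|W|},\qquad\E e^{C\kappa\cS_j([X]_j^+,\zeta)}\le2.
\end{equation}
Conditioning on $\zeta(x)$ decreases the covariance and adds a mean of Cameron--Martin norm $|\zeta(x)|/\sigma$. So \eqref{eq:gauss} holds conditionally, with an extra factor $w_{j+1}$. Conditioning at two points further apart than $\ell'$ gives the factor $w_{j+1}w'_{j+1}$.

Let $\E'$ be one of these conditional expectations and $w$ the corresponding factor. We also allow $\E'=\E[O\,\cdot\,]$ with $\E O^2\le C_A$, in which case $w=1$ and we use the Cauchy--Schwarz inequality.

We twice use the following consequence of Cauchy's estimate. Suppose that $F$ is analytic and bounded by $M$ on $|t|<1/\rho$. If this disc does not contain $1$, suppose also that $F(1)$ is defined and bounded by $M$. Then, for $k\le3$,
\begin{equation}\label{eq:taylor}
\Big|F(1)-\sum_{a<k}\frac{F^{(a)}(0)}{a!}\Big|\le C\rho^kM.
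\end{equation}
Indeed, for $\rho\le1/2$ one sums the tail of the series, and otherwise one bounds each term on the left.

\begin{lemma}\label{lem:nonlinear}
Let $\epsilon$ be small depending on $L$ and $A$, and set $\kappa_{j+1}=\kappa_j+C_A\|R\|_j$. Then $|\dot s|+|\dot y|+\ell^2N^{-2}|\dot E|\le C_A\|R\|_j$. For $0\le k\le3$, the difference between $\E'I_1$ and its Taylor polynomial in $t$ of degree less than $k$ has norm at most $C_A\epsilon^kw\mathfrak h$. The $k$-th Taylor coefficient satisfies the same bound with $\kappa_{j+1}=\kappa_j$. These bounds remain true with $A^{9/8}$ in place of $A$ at scale $j+1$. For conditional expectations they also hold in pinned norms.
\end{lemma}

\begin{proof}
For small $X$, let $\fn_X(\ph)$ be the average over $c\in[0,2\pi)$ of $\E\|R(X)\|_{j,\ph+c+\zeta}$. By \eqref{eq:gauss}, the sum of $\fn_X(0)$ over the small sets meeting a given $j$-block is at most $C\|R\|_j$. Near $X$, a coordinate function centred in $X$ agrees with a function of $j$-norm at most $C\ell$. By Cauchy's estimate, the quadratic term of $\Loc(X)$ therefore has coefficients at most $C\ell^2\fn_X(0)$. The other coefficients are at most $2\fn_X(0)$. This gives the first claim. With the Sobolev inequality it also gives
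\[
\mathcal J:=\sum_{Y\subseteq W}\|J(Y)\|_{j+1,\ph}\le C_A\epsilon\,(|W|+\cM+\cZ)+C_A\|R\|_j\sum_{W^+}|\nabla\ph|^2.
\]
It matters here that the term proportional to $s$ contains $\ph$ only through $\Delta\ph$.

Put $\hat A=A^{3/2}$ and fix $W=[U]_{j+1}$. In each term of \eqref{eq:I},
\[
|W|\le18+\sum_{X'}|[X']_{j+1}|+4\,\#\cY .
\]
We multiply by $\hat A^{|W|}$ and distribute this factor accordingly. The sum over $\cY$ is then at most $\exp(\hat A^4|t|\mathcal J)$.

The sets $[X']_j^+$ of distinct components are disjoint subsets of $V$. So their regulators multiply to at most $e^{\kappa_j\cS_j(V,\ph+\zeta)}$. By \eqref{eq:geom}, the sum of $\hat A^{|[Y]_{j+1}|}A^{-|Y|}$ over the possible sets $Y=[X']_j$ through a given block is at most $C_A$. The sum over $X$ is thus at most $C_A\mathfrak h\,e^{C_A|t|\epsilon|W|}$ times the regulator. For $|t|\epsilon$ small, \eqref{eq:reg} and \eqref{eq:gauss} now give
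\begin{multline*}
\sum_{[U]_{j+1}=W}\|\E'I_t(U)\|_{j+1,\ph}\\
\le C_Aw\mathfrak h\,A^{-5|W|/4}\exp\Big(\kappa_j\cS_{j+1}(W^+,\ph)-\frac\kappa2\cM+C_A|t|\|R\|_j\sum_{W^+}|\nabla\ph|^2\Big).
\end{multline*}
At $t=1$, the last term is absorbed by the increase of $\kappa_j$. For $|t|<1/(C_A\epsilon|W|^2)$, it is absorbed by $\kappa\cM/2$, by the second part of \eqref{eq:reg}. Apply \eqref{eq:taylor} and Cauchy's estimate with $\rho=C_A\epsilon|W|^2$, and use $|W|^6\le CA^{|W|/8}$.

The marked activities are evaluated only at $\ph+\zeta+f$. So the argument applies unchanged to pinned norms.
\end{proof}

\subsection{Contraction of the linear terms: proof of Lemma \ref{lem:step}}\label{app:linear}

\begin{lemma}\label{lem:linear}
With $\kappa_{j+1}=\kappa_j$, we have $\|\cL R\|_{j+1}\le CL^{-1}\|R\|_j$. In pinned norms, $\|\Pi T_{j+1}^0\|\le CL^{-1}w_{j+1}$.
\end{lemma}

\begin{proof}
Fix $W$ and let $\cS=\cS_{j+1}(W^+,\ph)$. By \eqref{eq:geom}, \eqref{eq:reg} and \eqref{eq:gauss}, large sets contribute at most
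\[
\|R\|_j\,e^{\kappa_j\cS}e^{L^2|W|}\,4L^2|W|\sum_{k\ge2|W|}(C/A)^k\le L^{-1}A^{-|W|}e^{\kappa_j\cS}\|R\|_j
\]
if $A$ is large. The same holds for $T_{j+1}^0$, with a factor $w_{j+1}$.

Let $X$ be small, with $[X]_{j+1}=W$. Let $x\in X$ and $\|f\|_{j+1}<h$, and put $\phi=\ph+f-(\ph+f)(x)$. Multiply $\phi$ by a cutoff on scale $\ell$ and use the Sobolev inequality on $W^+$. This shows that near $X$ the field $\phi$ agrees with a function of $j$-norm at most $\rho h/2$, where
\[
\rho=CL^{-1}(1+\cS^{1/2}).
\]
Similarly, $\phi-\mathsf l$ agrees near $X$ with a function of $j$-norm at most $C\rho/L$, for each of the affine functions $\mathsf l$ associated with $\ph+f$ at $x$. Put $\fn=\fn_X(0)+\fn_X(\ph)$.

For charge $0$, apply \eqref{eq:taylor} with $k=3$ to $t\mapsto\bar R_0(X,t\phi)$. The linear term vanishes because $R$ is even. Replacing $\phi$ by $\mathsf l$ in the quadratic term costs $C\rho^2L^{-1}\fn$. The total error is at most $C\rho^3\fn$.

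For $q\ne0$, shift the Gaussian integral by $\zeta\mapsto\zeta+i\,\mathrm{sgn}(q)\Gamma_{j+1}(\cdot-x)$. Near $X$, the function $\Gamma_{j+1}(\cdot-x)-\sigma^2$ agrees with a function of $j$-norm at most $C$. We choose $h\ge4C$. The change of density has modulus $e^{\sigma^2/2}$, and the constant part of the shift gives $e^{-|q|\sigma^2}$. Hence
\[
|\bar R_q(X,\ph+f')|\le L^{2-4|q|}\fn_X(\ph)\qquad\text{for real $\ph$ and }\|f'\|_j\le h/2.
\]
The charges $|q|\ge2$ therefore contribute at most $\sum e^{|q|h}L^{2-4|q|}\fn\le CL^{-6}\fn$. For $q=\pm1$ we have $\bar R_q(X,\ph+f)=e^{iq(\ph+f)(x)}\bar R_q(X,\phi)$. By \eqref{eq:taylor} with $k=1$, replacing $\phi$ by $0$ costs $C\rho L^{-2}\fn$. Since $\bar R_1(X,0)=\bar R_{-1}(X,0)$, averaging over $x$ and $\mathsf l$ gives
\[
\|\cL R(X)\|_{j+1,\ph}\le CL^{-3}(1+\cS)^{3/2}\fn.
\]

At most $CL^2$ sets $Y=[X]_j$ occur. Each has $|Y|\ge|W|$ and $\cS_j(Y^+,\ph+\zeta)\le CL^{-2}\cS+2\cS_j(Y^+,\zeta)$. By \eqref{eq:gauss}, the sum of $\fn$ over $X$ is at most $CL^2A^{-|W|}e^{\kappa\cS/2}\|R\|_j$. This proves the first claim.

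For $T_{j+1}^0$, let $x$ be the marked point. All small $X\supseteq D_j$ contribute to $U=D_{j+1}$. At most $C$ sets $[X]_j$ occur, each with at least nine blocks. Apply \eqref{eq:taylor} with $k=1$ to
\[
t\mapsto\E[H(X,\omega_{j+1}+\upsilon+t\phi+\zeta)\mid\eta_{j+1}].
\]
Since $\phi(x)=0$, only the pinned norm of $H$ is used. The projection $\Pi$ removes the value at $t=0$. We gain the factor $\rho$, and the second claim follows as above.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:step}]
Let $l=j+1$, and define $T_lH=\E[I_1\mid\eta_l]$, with $D=D_l$ and marked activity $H$. Components not containing $x$ are independent of $\eta_l$, so the identity for $Z_l[T_lH]$ follows like \eqref{eq:rep}. The value at $t=0$ is $T_l^0H$. Thus (a) follows from Lemmas~\ref{lem:nonlinear} and~\ref{lem:linear}, for small $\delta$. Part (b) is the Taylor coefficient of order one, without the terms linear in $R$. These terms and the remainder are $O(g_l^2w_l)$.

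For (c), let $V_j(U)=\sum_{X\cup D_j=U}\prod_{X'}K_j(X')$. Then $Z_j[V_j]=Z_j$. Both $V_l$ and $\E T_lV_j$ equal $\E I_1$ with $D=D_l$ and no marked activity, and $I_0=\one$ in this case. So Lemma~\ref{lem:nonlinear} bounds $V_l-\one$. Define $V_0''$ in the same way with both cores. The bounds at scale $0$ hold because each site of $X$ carries a factor $O(z)$.

For (d), use \eqref{eq:I} with both cores. If they end up in different components, the sum and the expectation factorise. Otherwise $|[U]_l|\ge|x-x'|/(12\ell_l)$, and the spare factor $A^{-|[U]_l|/8}$ in Lemma~\ref{lem:nonlinear} is at most $2^{-|x-x'|/\ell_l}$.
\end{proof}

\subsection{Flow of the couplings: proof of Proposition \ref{prop:flow}}\label{app:flow}

Constants may again depend on $L$ and $A$. Let $\epsilon_j=|s_j|+|y_j|$. We iterate the map for as long as $\epsilon_j$ is small and $\kappa_j\le2\kappa$.

\emph{Second order.} By Lemma~\ref{lem:nonlinear}, $R_{j+1}$ is $\cL R_j$, plus a bounded quadratic form in $(s_j,y_j,R_j)$, plus a third-order error. Let $R_0^{(2)}$ be the quadratic part of $R_0$. Define $R_{j+1}^{(2)}(s,y)$ as $\cL R_j^{(2)}(s,y)$ plus this quadratic form at $(s,y,0)$. Since $\|\cL\|\le1/2$, the quadratic forms $R_j^{(2)}$ are uniformly bounded. As $\epsilon_{j+1}=\epsilon_j+O(\|R_j\|_j)$, induction gives
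\[
\|R_j-R_j^{(2)}(s_j,y_j)\|_j\le C\epsilon_j^3.
\]
The map commutes with the shift $\ph\mapsto\ph+\pi$, which changes the sign of $y$. Hence there are bounded coefficients, independent of the initial condition, such that
\begin{equation}\label{eq:second}
s_{j+1}=s_j+\alpha_jy_j^2+\alpha_j's_j^2+O(\epsilon_j^3),\qquad y_{j+1}=y_j+\alpha_j''s_jy_j+O(\epsilon_j^3).
\end{equation}
We need only their partial sums. We claim that, with $\alpha=\frac\pi4c_*\log L>0$,
\begin{equation}\label{eq:sums}
\sum_{j<k}\alpha_j=\alpha k+O(1),\qquad\sum_{j<k}\alpha_j'=O(1),\qquad\sum_{j<k}\alpha_j''=4\pi\sigma^2k+O(1).
\end{equation}

To prove this, fix $k$ and $N$ with $n\ge k$, and expand $\log Z_k$ to second order as $(s_0,z)\to0$. By \eqref{eq:second}, the sums in \eqref{eq:sums} are the second-order coefficients of $s_k$ and $y_k$. By \eqref{eq:rep}, up to a constant and terms of third order,
\begin{multline*}
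\log Z_k(\ph)=-s_kQ(\ph)+y_kL^{-2k}\sum_x\cos\ph(x)\\
+\sum_XR_k^{(2)}(X,\ph)-\frac{z^2L^{-4k}}2\sum_{|x-x'|\le10\ell_k}\cos\ph(x)\cos\ph(x').
\end{multline*}
Take $\ph=c+tf$, where $f(x)=\cos(px_1)$ with $p\in\frac{2\pi}N\Z$ and $p\ell_k\in[1,2]$. For real $c$ and $|t|<h/4$, the second line is $O((s_0^2+z^2)N^2L^{-2k})$, uniformly in $k$. Also $Q(f)\asymp N^2L^{-2k}$. Thus, up to bounded errors in their coefficients, we can read off $s_k$ from the coefficient of $t^2$ averaged over $c$, and $y_k$ from the coefficient of $\cos c$ at $t=0$.

On the other hand, $Z_k(\ph)=\E Z_0(\ph+\zeta)$ where $\zeta$ has covariance $\Gamma=\Gamma_{0,k}$. So the second-order part of $\log Z_k$ is half the variance of $-s_0Q(\ph+\zeta)+z\sum_x\cos(\ph+\zeta)(x)$. Its three terms are as follows.
\begin{itemize}
\item The coefficient of $s_0^2$ is a constant plus $\frac12(\Delta\ph,\Gamma\Delta\ph)=O(t^2Q(f))$.
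\item The coefficient of $s_0z$ at $t=0$ is $Q(\Gamma)L^{-2k}N^2\cos c$.
\item The coefficient of $z^2$, averaged over $c$, is
\[
\frac14\sum_{x,x'}e^{-\Gamma(0)}(e^{\Gamma(x-x')}-1)\cos t(f(x)-f(x')).
\]
Its coefficient of $t^2$ is
\[
-\frac{Q(f)}4\sum_{|x|\le\ell_k}e^{-\Gamma(0)}(e^{\Gamma(x)}-1)\frac{1-\cos px_1}{1-\cos p}=-Q(f)\Big(\frac\pi4c_*\log\ell_k+O(1)\Big),
\]
by the second formula in \eqref{eq:Gamma}.
\end{itemize}
Together with the first formula in \eqref{eq:Gamma}, this proves \eqref{eq:sums}.

Let $a_k,a_k',a_k''$ be the three $O(1)$ terms in \eqref{eq:sums}, and put
\[
\hat s_j=-4\pi\sigma^2(s_j-a_jy_j^2-a_j's_j^2),\qquad\hat y_j=(4\pi\sigma^2\alpha)^{1/2}y_j(1-a_j''s_j).
\]
Then \eqref{eq:second} becomes Kosterlitz's recursion:
\begin{equation}\label{eq:KT}
\hat s_{j+1}=\hat s_j-\hat y_j^2+O(\epsilon_j^3),\qquad\hat y_{j+1}=\hat y_j-\hat s_j\hat y_j+O(\epsilon_j^3).
\end{equation}

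\emph{Admissible trajectories.} Call $(N,\beta,z)$ \emph{admissible} if $0<z\le z_0$ and
\begin{equation}\label{eq:adm}
|\hat s_j|\le2\hat y_j\quad\text{and}\quad\hat y_j\le\delta\qquad\text{for all }j\le n.
\end{equation}
Let $\varrho_j=\hat s_j/\hat y_j$. While \eqref{eq:adm} holds, \eqref{eq:KT} gives
\[
\varrho_{j+1}=\varrho_j+\hat y_j(\varrho_j^2-1)+O(\hat y_j^2),\qquad\frac1{\hat y_{j+1}}=\frac1{\hat y_j}+\varrho_j+O(\hat y_j).
\]
Thus $\varrho$ decreases by at least $\hat y_j/4$ when $|\varrho_j|\le3/4$, and increases when $|\varrho_j|\ge3/2$. In particular it never falls below $-2$. The trajectory passes through the following phases in this order, and some of them may be empty.
\begin{enumerate}
\item[I.] $\varrho>1/2$. Here $1/\hat y$ increases by between $1/4$ and $3$ per step.
\item[II.] $|\varrho|\le1/2$. The sum of $\hat y_j$ over this phase is bounded. So $\hat y$ changes by a bounded factor, and the phase lasts at most $C/\hat y$ steps.
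\item[III.] $\varrho<-1/2$. Here $1/\hat y$ decreases by between $1/4$ and $3$ per step.
\end{enumerate}
If \eqref{eq:adm} holds up to time $k$, it follows that $\hat y_j\le C/(\delta^{-1}+j)$ in phases I and II, and $\hat y_j\le C/(\delta^{-1}+k-j)$ in phase III. Hence $\sum_{j\le k}\|R_j\|_j\le C\delta$ and $\kappa_{k+1}\le\kappa+C\delta<2\kappa$. So the iteration is defined up to and including the first time at which \eqref{eq:adm} fails.

For admissible triples we obtain \eqref{eq:flow1} and the bound on $E_{j+1}-E_j$. Summing $\log(\hat y_{j+1}/\hat y_j)=4\pi\sigma^2s_j+O(g_j^2)$ gives \eqref{eq:flow2}. If $\beta=8\pi$, then $\varrho_0=0$, and (c) follows from the description of phases II and III.

\emph{The separatrix.} Fix $z\le z_0$, and let $\beta_+$ be the value of $\beta$ with $\varrho_0=3$. For $\beta\in[8\pi,\beta_+]$, we say that $\beta\in\mathcal U_1$ if \eqref{eq:adm} first fails through $\hat y>\delta$, and that $\beta\in\mathcal U_2$ if it first fails through $\varrho>2$.

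In phases I and II we have $\hat y\le Cz<\delta/2$. Once $\varrho\ge3/2$, the trajectory remains in phase I. Each $(s_j,y_j)$ is continuous in $\beta$, being given by finitely many dominated Gaussian integrals. Therefore $\mathcal U_1$ and $\mathcal U_2$ are disjoint and relatively open. They contain $8\pi$ and $\beta_+$ respectively.

Let $\beta_c$ be the smallest point not in $\mathcal U_1$. It is not in $\mathcal U_2$ either, so it satisfies \eqref{eq:adm} at all times. Phases II and III have finite length, so this trajectory stays in phase I. Hence $1/\hat y_n\asymp1/z+n$, which is (a). Also $\varrho_0\in(1/2,2]$, which gives $\beta_c-8\pi\asymp z$.

Finally let $8\pi\le\beta<\beta_c$. Then $\beta\in\mathcal U_1$, so $(N,\beta,z)$ is not admissible for large $N$. Suppose it is not admissible for a given $N$. The set of $\beta'\in[\beta,\beta_c]$ for which $(N,\beta',z)$ is admissible is closed and contains $\beta_c$. Let $\beta'>\beta$ be its minimum. For parameters just below $\beta'$, $\hat y$ exceeds $\delta$ by time $n$. By continuity, $\max_{j\le n}\hat y_j=\delta$ at $\beta'$. This value can be reached only in phase III, where $\hat y$ increases. So $\hat y_n=\delta$, which proves (b). \qed

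\end{document}
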